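\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\id}{\operatorname{id}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\title{On convex surfaces with ergodic geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The round metric of the two-sphere is shown to be a $C^2$-limit of smooth conformal metrics whose geodesic flows are ergodic, indeed Bernoulli, for the Liouville measure. In particular there exist smooth strictly convex surfaces in $\R^3$ with ergodic geodesic flow. The proof extends Guillemin's construction of Zoll metrics to rapidly oscillating prescribed dynamics. In Lorentzian signature, real-analytic spacelike Zoll M\"obius strips of non constant curvature are constructed.
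\end{abstract}

\section{Introduction}
A Riemannian surface is called Zoll if its geodesics are simple, closed and of equal length. A Lorentzian surface is called spacelike Zoll if this holds for its spacelike geodesics. The models are the round sphere and de Sitter space. Guillemin \cite{Guillemin} proved that the round sphere has many conformal Zoll deformations, while by Green \cite{Green} the round projective plane has none. With these two theorems as a guide, Mounoud and Suhr \cite{MS} built spacelike Zoll surfaces with a Killing field, by computing how a deformation shifts a geodesic after one turn and requiring the shift to vanish. A more general question lies behind these works: which dynamics can be obtained by deforming a metric whose geodesics are closed?

The main result of this article is that the opposite extreme is reached. \emph{Every $C^2$-neighborhood of the round metric on $S^2$ contains a $C^\infty$ conformal metric whose geodesic flow is Bernoulli for the Liouville measure}, see Theorem \ref{theo_main}. These metrics have positive curvature, so they are induced by smooth strictly convex surfaces of $\R^3$. On these surfaces almost every geodesic is equidistributed in the unit tangent bundle, see Corollary \ref{coro_convex}.

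Ergodic geodesic flows on $S^2$ were constructed by Donnay \cite{Donnay} and by Burns and Gerber \cite{BG}; see \cite{BGR} for higher dimensional spheres. The surfaces of \cite{Donnay,BG} have regions of negative curvature. Katok \cite{Katok73} found ergodic Finsler metrics close to the round one, but they are not reversible. Knieper and Weiss obtained positive topological entropy in positive curvature \cite{KW94}, and asked in \cite{KW02} whether the geodesic flow of a positively curved $2$-sphere can have positive Liouville entropy or be ergodic. Burns and Weiss \cite{BW} found nearly dense orbits on positively curved spheres of dimension at least three. Positive metric entropy was obtained by Burago and Ivanov \cite{BI} for reversible Finsler metrics near the round $S^4$, by Berger and Turaev \cite{BT} for disc maps near the identity, and very recently in \cite{Entropy} for Riemannian metrics $C^\infty$-close to the round $S^2$. The last result is the closest to ours and answers the entropy part of the question. Theorem \ref{theo_main} answers the ergodicity part. Our metrics are not claimed to be analytic, nor $C^3$-close to the round one.

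The proof has a dynamical half and an analytic half. We first construct Bernoulli Reeb flows that are invariant under the reversal of geodesics. The great circles are made to drift slowly, with period of order $T$, and a fixed hyperbolic map is inserted along the drift. The drift has saddles, near which the time of passage has a pole. This pole allows the twist to change sign without ever being small, so that no elliptic island appears. We then show that these flows are smoothly conjugate to Riemannian geodesic flows. The perturbation is not $C^\infty$-small, so the usual Nash--Moser theorem does not apply. Theorem \ref{theo_osc} replaces it and needs, roughly, only slightly more than three small derivatives. A strong twist of the space of great circles brings the perturbation just short of this threshold, and a cancellation in the Funk transform supplies the rest.

Several ideas are borrowed. The insertion of a map along a slow drift resembles the plugins of Berger, Gourmelon and Helfter \cite{BGH}, and the slow-down at cone points is due to Katok \cite{Katok79}. The linear analysis uses the vertical Fourier decomposition of Guillemin and Kazhdan \cite{GK} and the commutation property of the fibrewise Hilbert transform found by Pestov and Uhlmann \cite{PU}.

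Finally we come back to the Lorentzian version of Green's theorem. The M\"obius strips with closed spacelike geodesics and non constant curvature given in \cite{MS} are not analytic, and they are modelled on non trivial covers of de Sitter space. Theorem \ref{theo_mobius} gives explicit analytic spacelike Zoll M\"obius strips of non constant curvature whose orientation cover is conformal to de Sitter space itself. Its proof is elementary and independent of the rest.

Here is the plan. Section \ref{sec_contact} realizes very small perturbations of a contact form by conformal metrics, and section \ref{sec_osc} extends this to oscillating perturbations. Section \ref{sec_model} describes the hyperbolic map, and section \ref{sec_reeb} inserts it into a Reeb flow. Section \ref{sec_spheres} contains the main theorem and section \ref{sec_liouville} the Lorentzian examples.

\section{Reversible contact forms}\label{sec_contact}
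Let $g_0$ be the round metric of $S^2\subset\R^3$ and $P$ its unit tangent bundle. We denote by $\lambda_0$ the Liouville form, by $X$ the geodesic vector field, by $\varphi_t$ its flow and by $V$ the generator of the rotation of the fibres. We set $H=[V,X]$. The group $\operatorname{SO}(3)$ acts simply transitively on $P$ and preserves all these objects. A function on $P$ is called \emph{even} or \emph{odd} according to its behaviour under $\iota(x,v)=(x,-v)$, and \emph{basic} if it depends on $x$ only. All functions are smooth unless otherwise stated.

For an even function $a$ we set $\lambda_a=e^a\lambda_0$. We write $a\sim a'$ if $\Psi^*\lambda_a=\lambda_{a'}$ for a diffeomorphism $\Psi$ commuting with $\iota$. Such a $\Psi$ conjugates the Reeb flows and matches the contact volumes. If $f$ is basic, the map $(x,v)\mapsto(x,e^{-f}v)$ identifies $\lambda_f$ with the Liouville form of $g_f=e^{2f}g_0$. The geodesic flow of $g_f$ is then the flow $\varphi^f_t$ of the Reeb field
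$$X_f=e^{-f}\big(X+(Hf)V\big).$$

The H\"older norms are denoted by $\|\cdot\|_r$ and the $L^2$ Sobolev norms by $|\cdot|_s$. We freely use the interpolation inequalities and the resulting estimates for products, compositions and flows \cite{Hamilton}.

The following proposition is a variant of Guillemin's theorem; see \cite{Entropy} for another realization result near the round metric. What matters below is the polynomial dependence on $\mu$.

\begin{prop}\label{prop_NM}
There exist $\e_0>0$ and $\mu_*>0$ with the following property. Let $f$ be basic, $h$ even and $\mu\ge\mu_*$. If
$$\|f\|_2\le\e_0,\qquad \|h\|_2\le\mu^{-30},\qquad 1+\|f\|_{121}+\|h\|_{120}\le\mu^{120},$$
then $f+h\sim f'$ for a smooth basic function $f'$ with $\|f'-f\|_3\le\mu^{-1}$.
\end{prop}

\begin{lem}\label{lem_step}
Let $f,\phi$ be basic, $h$ even and $u$ odd. Let $\Psi_t$ be the flow of the contact vector field $Y$ defined by $\lambda_f(Y)=-u$. Then $\Psi_1$ commutes with $\iota$ and $\Psi_1^*\lambda_{f+h}=\lambda_{f+\phi+h'}$, where
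\begin{equation}\label{eq_step}
h'=h\circ\Psi_1-\int_0^1(X_fu)\circ\Psi_t\,dt-\phi .
\end{equation}
If $\|f\|_2$, $\|u\|_2$ and $\|h\|_1$ are at most $1$, then
\begin{align*}
\|h'\|_0&\le\|h-X_fu-\phi\|_0+C\|u\|_1(\|h\|_1+\|u\|_2),\\
\|h'\|_j+\|\Psi_1\|_j&\le C_j(1+\|h\|_j+\|\phi\|_j+\|u\|_{j+1}+\|f\|_{j+1}),
\end{align*}
and $\|\Psi_1\|_1\le C$.
\end{lem}

\begin{proof}
Both $\lambda_f$ and $u$ change sign under $\iota$, so $Y$ is invariant. The identity $\mathcal L_Y\lambda_f=-(X_fu)\lambda_f$ gives \eqref{eq_step}. Since $Y$ is a fixed first order differential expression in $e^{-f}u$, we have $\|Y\|_j\le C_j(\|u\|_{j+1}+\|f\|_{j+1}\|u\|_0)$. In particular $\Psi_t$ moves points by at most $C\|u\|_1$, $\|Y\|_1\le C$ and $\|\Psi_t\|_j\le C_j(1+\|Y\|_j)$. The estimates follow.
\end{proof}

We fix $\e_0<1/2$ such that the curvature $K$ of $g_f$ is at least $1/2$ whenever $\|f\|_2\le2\e_0$.

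\begin{lem}\label{lem_tame}
Let $\|f\|_2\le2\e_0$. There is a linear map $L_f$ from even to odd functions such that $h-X_fL_fh$ is basic and
$$|L_fh|_s\le C_s(\|h\|_{s+1}+\|f\|_{s+1}\|h\|_2)\qquad\text{for all integers }s\ge1.$$
\end{lem}

\begin{proof}
In this proof $|\cdot|$ is the $L^2$ norm for the Liouville measure of $g_f$, which is uniformly equivalent to $|\cdot|_0$. Let $\Omega_k=\ker(V-ik)$, and let $w_k$ be the component in $\Omega_k$ of a function $w$. Recall from \cite{GK,PSU} that $X_f=X_++X_-$, where the operators $X_\pm\colon\Omega_k\to\Omega_{k\pm1}$ are elliptic, $X_+^*=-X_-$ and $[X_+,X_-]=\frac i2KV$. Hence for $v\in\Omega_k$ with $k\ge1$,
$$|X_-v|^2\ge|X_+v|^2+\tfrac k4|v|^2 .$$
So $X_+X_-$ is invertible on $\Omega_k$. If $X_+X_-v=w+X_-w'$, the scalar product with $v$ gives $|X_-v|\le2k^{-1/2}|w|+|w'|$.

By linearity and density we may assume that $h$ has finitely many non zero components. By descending induction on the even integer $k\ge2$, we solve $X_+u_{k-1}=h_k-X_-u_{k+1}$ with $u_{k-1}\in X_-\Omega_k$, and we set $L_fh=u=2\re\sum u_k$. Then $h-X_fu$ is basic and $|u_k|\le2\sum_{j>k}j^{-1/2}|h_j|$. The Cauchy--Schwarz inequality gives $|u_k|\le Ck^{-s-1}|V^{s+1}h|$, so that
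\begin{equation}\label{eq_vertical}
|V^su|\le C|V^{s+1}h| .
\end{equation}

The other derivatives are controlled by the Pestov identity \cite{PSU},
$$|X_fVw|^2+|X_fw|^2=|VX_fw|^2+\langle KVw,Vw\rangle .$$
For odd $w$ we have $|w|\le|Vw|$, and $(X_f,[V,X_f],V)$ is a frame. Thus $|w|_1\le C(|VX_fw|+|Vw|)$. We apply this to $w=Du$, where $D$ is a product of at most $s$ generators of the $\operatorname{SO}(3)$-action. The operator $D$ commutes with $X$ and $V$, and $VX_fu=Vh$. The coefficients of $X_f$ and their $V$-derivatives involve only one derivative of $f$. Therefore
\begin{align*}
|u|_{s+1}&\le C_s\Big(\|h\|_{s+1}+|Vu|_s+\sum_{j=1}^s\|f\|_{j+1}|Vu|_{s+1-j}\Big)\\
&\le C_s\big(\|h\|_{s+1}+|Vu|_s+\|f\|_{s+2}|Vu|\big).
\end{align*}
Since $V$ commutes with the bi-invariant Laplacian of $P\simeq\operatorname{SO}(3)$, we have $|Vu|_s\le\e|u|_{s+1}+C_{s,\e}|V^{s+1}u|$ for every $\e>0$. We absorb the first term and conclude with \eqref{eq_vertical}.
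\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_NM}]
We use Moser's iteration. Let $\mu_n=\mu^{(3/2)^n}$, and let $S_n$ be the spectral projection of the bi-invariant Laplacian on $[0,\mu_n^2]$. It preserves odd functions and basic functions. Start with $(f_1,h_1)=(f,h)$. Given $(f_n,h_n)$, set $u=L_{f_n}h_n$ and $\phi=h_n-X_{f_n}u$. Lemma \ref{lem_step}, applied with $S_nu$ and $S_n\phi$, defines $f_{n+1}=f_n+S_n\phi$ and $h_{n+1}$.

Let $\delta_n=\|h_n\|_2$ and $m_n(s)=1+\|f_n\|_{s+1}+\|h_n\|_s$. We prove by induction that
$$\|f_n\|_2\le2\e_0,\qquad\delta_n\le\mu_n^{-20},\qquad m_n(120)\le\mu_{n-1}^{120}.$$
Lemma \ref{lem_tame} gives $|u|_1+|\phi|_0\le C\delta_n$ and $|u|_{s-1}+|\phi|_{s-2}\le C_sm_n(s)$. By the Sobolev inequality and Lemma \ref{lem_step} we get, for $s\ge4$,
\begin{align}
\|S_nu\|_{j+1}+\|S_n\phi\|_j&\le C_j\mu_n^{j+2}\delta_n,\label{eq_a}\\
m_{n+1}(s)&\le C_s\big(m_n(s)+\mu_n^{s+3}\delta_n\big),\label{eq_b}\\
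\|h_{n+1}\|_0&\le C\mu_n^5\delta_n^2+C_s\mu_n^{4-s}m_n(s).\label{eq_c}
\end{align}
Let $\mu_*$ be large. Then \eqref{eq_a} gives $\|f_{n+1}-f\|_3\le\mu^{-1}$, \eqref{eq_b} gives $m_{n+1}(120)\le\mu_n^{120}$, and \eqref{eq_c} gives $\|h_{n+1}\|_0\le C\mu_n^{-35}$. By interpolation $\delta_{n+1}\le C\mu_n^{-32}\le\mu_{n+1}^{-20}$, which closes the induction.

For every fixed $s$, \eqref{eq_b} now gives $m_{n+1}(s)=O(\mu_n^s)$ as $n\to\infty$. Assume that $\delta_n=O(\mu_n^{-q})$ with $q\ge20$. Then \eqref{eq_c} and interpolation, with $s$ large, give $\delta_{n+1}=O(\mu_n^{8-2q})=O(\mu_{n+1}^{-q-1})$. Hence $\delta_n$ decays faster than any power of $\mu_n$. By \eqref{eq_a} the functions $S_n\phi$ and the vector fields used are summable in every $C^j$. So $f_n$ converges in $C^\infty$, $h_n$ tends to $0$, and the composed diffeomorphisms converge in $C^\infty$ together with their inverses.
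\end{proof}

\section{Oscillating perturbations}\label{sec_osc}
In this section all objects depend on a large parameter $N$, and $\mu$ is a fixed positive power of $N$.

\begin{defi}
We write $p\lesssim q$ if $p=O(N^\e q)$ for every $\e>0$. A family $w$ of functions or maps has frequency at most $\mu$ if there is a constant $c$ such that $\|w\|_j=O(\mu^{j+c})$ for all $j$.
\end{defi}

Let $w$ have frequency at most $\mu$ and let $\|w\|_0\lesssim\delta$, where $\delta$ is a power of $N$. Interpolation with a high norm gives $\|w\|_r\lesssim\mu^r\delta$ for every real $r\ge0$. Consequently an operator that is bounded from $C^{j+\e}$ to $C^j$ for all $j$ and $\e>0$ preserves these two properties. So does composition with a $C^1$-bounded family of maps of frequency at most $\mu$.

\begin{thm}\label{theo_osc}
Let $0<\gamma<1$. Let $f$ be basic and $h$ even, both of frequency at most $\mu$, with $\|f\|_2\lesssim\mu^{-\gamma}$ and $\|h\|_0\lesssim\mu^{-3-\gamma}$. Then the following holds for large $N$.
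\begin{enumerate}
\item For any fixed $q$ there is a $C^1$-bounded family of diffeomorphisms $\Psi$ commuting with $\iota$ such that $\Psi^*\lambda_{f+h}=\lambda_{f'+h'}$, where $f'$ is basic, $\|f'-f\|_0\lesssim\mu^{-2-\gamma}$ and $\|h'\|_0\lesssim\mu^{-q}$. The families $\Psi$, $f'$ and $h'$ have frequency at most $\mu$.
\item There is a smooth basic function $f''$ such that $f+h\sim f''$ and $\|f''-f\|_{2+\gamma/2}\to0$.
\end{enumerate}
\end{thm}

The point is to solve the linearized equation without losing derivatives on $u$.

\begin{lem}\label{lem_sharp}
Let $f$ be as in Theorem \ref{theo_osc}. Let $h$ be even, of frequency at most $\mu$, with $\|h\|_0\lesssim\delta$, where $\delta$ is a power of $N$. Then there are an odd function $u$ and a basic function $\phi$, of frequency at most $\mu$, such that
$$\|u\|_0\lesssim\delta,\qquad\|\phi\|_0\lesssim\mu\delta,\qquad\|h-X_fu-\phi\|_0\lesssim\mu^{-\gamma}\delta .$$
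If $f=0$, then $h=Xu+\phi$.
\end{lem}

\begin{fact}\label{fact_comm}
Let $Z$ be a classical pseudodifferential operator of order $0$ on $P$ and let $\e>0$. If $\kappa$ is a diffeomorphism at small $C^1$-distance $d$ from the identity, then $\|[\kappa^*,Z]w\|_0\le C_\e d\|w\|_\e$.
\end{fact}

\begin{proof}
If $k$ is the kernel of $Z$, then
$$Zw(x)=w(x)Z1(x)+\int k(x,y)\big(w(y)-w(x)\big)\,dy .$$
In a chart $k(x,y)=\tilde k(x,x-y)$ with $|\partial_x^\alpha\partial_z^\beta\tilde k(x,z)|\le C|z|^{-3-|\beta|}$. Since $|(\kappa x-\kappa y)-(x-y)|\le Cd|x-y|$, we get
$$|k(\kappa x,\kappa y)\operatorname{Jac}\kappa(y)-k(x,y)|\le Cd\,|x-y|^{-3}.$$
The factor $w(\kappa y)-w(\kappa x)$ makes this integrable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_sharp}]
Let $\Pi w=\sum_{k\ge1}w_k$. This is the Szeg\H o projection in each fibre, so it is bounded from $C^{j+\e}$ to $C^j$. We transport $h$ by the flow to the microlocal region that $\Pi$ does not see.

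If $\xi\neq0$ is a covector with $\xi(X)=0$, then $\xi((\varphi_t)_*V)$ is a non zero combination of $\cos t$ and $\sin t$. It is negative at one of the times $t_j=j\pi/2$, $1\le j\le4$. A microlocal partition of unity, with a parametrix of $X$ where $\xi(X)\neq0$, therefore gives
$$\id=XB_0+B_1+\dots+B_4 .$$
Here $B_0$ has order $-1$, and for $j\ge1$ the operator $B_j$ has order $0$ and microsupport in $\{\xi((\varphi_{t_j})_*V)<0\}$. Choose $Z$ of order $0$, with microsupport in $\{\xi(V)<0\}$, such that the operators $(1-Z)\varphi_{t_j}^*B_j$ are smoothing. The operator $\Pi Z$ is smoothing too. Indeed, in a local trivialization of $P$ the Fourier transform of $Zw$, multiplied by a basic cutoff function, decays rapidly on the half space $k\ge0$. None of these operators depends on $N$.

Set
$$w=B_0h-\sum_{j=1}^4\int_0^{t_j}(\varphi^f_t)^*B_jh\,dt,\qquad p_j=\varphi_{t_j}^*B_jh,\qquad\kappa_j=\varphi_{-t_j}\circ\varphi^f_{t_j}.$$
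The $C^1$-distance from $\kappa_j$ to the identity is $O(\|f\|_2)$. We have
$$h-X_fw=(X-X_f)B_0h+\sum_j\kappa_j^*p_j=r+\sum_j\big(Z\kappa_j^*p_j+(1-Z)p_j\big),$$
where
$$r=(X-X_f)B_0h+\sum_j\big([\kappa_j^*,Z]p_j+(\kappa_j^*-1)(1-Z)p_j\big).$$
All these functions have frequency at most $\mu$. We have $\|w\|_0\lesssim\delta$, and $\|r\|_0\lesssim\mu^{-\gamma}\delta$ by Fact \ref{fact_comm}. Moreover $\Pi(h-X_fw)=\Pi r+h^\flat$ with $\|h^\flat\|_j\lesssim\delta$ for all $j$.

For a complex function $p$ let $\mathcal Ep$ be the even part of $2\re\Pi p$, and let $u'$ be the odd part of $2\re\Pi w$. The function $h-\mathcal Eh$ is basic. So is $X_fu'-\mathcal EX_fw$, because $X_f$ shifts the Fourier degree by $\pm1$. For $u=u'+L_0\mathcal Eh^\flat$ we obtain
$$h-X_fu=\phi+\mathcal Er+(X-X_f)L_0\mathcal Eh^\flat$$
with $\phi$ basic. This gives the three estimates. The last two terms vanish if $f=0$.
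\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_osc}]
Suppose $\|h\|_0\lesssim\delta\le\mu^{-3-\gamma}$. Apply Lemma \ref{lem_step} with the functions given by Lemma \ref{lem_sharp}. All frequencies remain at most $\mu$, and $\|\phi\|_0\lesssim\mu^{-2-\gamma}$, so $f+\phi$ satisfies the same hypotheses as $f$. The new error satisfies
$$\|h'\|_0\lesssim\mu^{-\gamma}\delta+\mu^3\delta^2\lesssim\mu^{-\gamma}\delta .$$
A number of steps independent of $N$ proves the first assertion. For $q=40$ we have $\|h'\|_2\lesssim\mu^{-38}$ and, by interpolation, $\|f'\|_{121}+\|h'\|_{120}\lesssim\mu^{119}$. Proposition \ref{prop_NM} then gives the second assertion.
\end{proof}

\section{The hyperbolic model}\label{sec_model}
Let $\A=\R/2\pi\Z\times[-1,1]$, with coordinates $(t,z)$ and area form $dt\wedge dz$. We set $R(t,z)=(-t,z)$ and $D_\theta(t,z)=(t+\theta(z),z)$. A number $\delta\in(0,1/8)$ is fixed throughout this section.

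\begin{defi}
An $M$-twist is a smooth function $\theta$ on $[-1,1]\smallsetminus\{z_*\}$, for some $|z_*|<\delta$, such that
\begin{enumerate}
\item $\theta$ vanishes for $|z|\ge1/4$ and tends to $+\infty$ at $z_*$;
\item $\theta'\ge0$ for $z<z_*$ and $\theta'\le0$ for $z>z_*$;
\item $|\theta'|\ge M$ for $|z|\le\delta$.
\end{enumerate}
\end{defi}

We construct one diffeomorphism $\Phi_0$ of $\A$ such that $\Phi_0D_\theta$ is hyperbolic for all $M$-twists $\theta$, when $M$ is large.

Choose a smooth odd function $p_0$ with $p_0(x+1)=p_0(x)+2$, such that $p_0'=3$ for $|x|\le(1-\delta)/4$ and $p_0'=-3$ for $|x-\frac12|\le(1-\delta)/4$. On $\R^2$ consider
$$\Phi^\circ(x,y)=(p_0(x)-y,x),\qquad\varsigma(x,y)=(y,x),\qquad Q(x,y)=x^2-y^2 .$$
We have $\varsigma\Phi^\circ\varsigma=(\Phi^\circ)^{-1}$. Let $\Delta$ be the group of maps $w\mapsto\pm w+(m,n)$, where $m,n$ are integers of the same parity. We call the points $(m/2,n/2)$ the \emph{cone points}. They project to four points of the sphere $\R^2/\Delta$. Both $\Phi^\circ$ and $\varsigma$ descend to this sphere and fix these four points.

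Near a cone point $\Phi^\circ$ is affine, with linear part $\left(\begin{smallmatrix}\pm3&-1\\1&0\end{smallmatrix}\right)$. Its two eigenlines are $Q$-orthogonal and are exchanged by $\varsigma$. So there are area preserving linear coordinates $s=(s_1,s_2)$ in which $Q=s_1^2-s_2^2$, $\varsigma(s)=(s_2,s_1)$, and the linear part is $\pm\operatorname{diag}(e^\nu,e^{-\nu})$ with $\nu>0$. Following Katok \cite{Katok79}, we replace this diagonal matrix by the time $\nu$ map of
\begin{equation}\label{eq_slow}
\dot s=\psi(|s|^2)\,(s_1,-s_2),\qquad\text{where }\psi(b(I))=b'(I).
\end{equation}
Here $b$ is a smooth convex function on $[0,\infty)$ that equals $e^{-1/I}$ near $0$ and has slope $1$ outside a small neighborhood of $0$. Thus $\psi$ is non decreasing and positive on $(0,\infty)$, and equals $1$ away from $0$. Call the modified map $\Phi$. It agrees with $\Phi^\circ$ outside a union $U$ of small discs around the cone points. It preserves $\Omega=\psi^{-1}dx\wedge dy$ and satisfies $\varsigma\Phi\varsigma=\Phi^{-1}$.

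Write $s_1+is_2=\sqrt{b(I)}\,e^{i\vartheta/2}$. Then $\Omega$ is a constant multiple of $dI\wedge d\vartheta$, and \eqref{eq_slow} is generated by a multiple of the Hamiltonian $b(I)\sin\vartheta$, which is flat at $I=0$. On $\R^2/\Delta$ we blow up the images of $(0,0)$ and $(\frac12,\frac12)$ into boundary circles $\{I=0\}$. At the two other points we take $\sqrt I e^{i\vartheta}$ as a chart. We obtain a closed annulus on which $\Omega$, $\Phi$ and $\varsigma$ are smooth. Its area is $4\ell$, with $\frac14<\ell<\frac12$.

On the band $|x-\frac14|\le\frac18$ we use the coordinates
$$t=\pi\big(\tfrac12p_0(x)-y\big),\qquad z=(x-\tfrac14)/\ell .$$
In them the involution $\varsigma\Phi$ reads as $R$. The complement of the band consists of two annuli of equal area, on each of which $\varsigma\Phi$ is a reflection. So $(t,z)$ extends to a diffeomorphism onto $\A$ that conjugates $\varsigma\Phi$ to $R$. By Moser's argument, with primitives that are anti-invariant under $R$, we may assume that it carries $\Omega$ to a constant multiple of $dt\wedge dz$. Thus $\Phi$ is an area preserving diffeomorphism of $\A$ with $R\Phi R=\Phi^{-1}$.

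\begin{lem}\label{lem_ham}
There is a smooth function $\zeta(z)$, equal to $0$ for $z\le-\delta$ and to an element of $\pi\Z$ for $z\ge\delta$, with the following property. The map $\Phi_0=D_{-\zeta}\Phi D_{-\zeta}$ is the flow, from $\tau=-1$ to $\tau=1$, of a Hamiltonian $k_0(\tau,t,z)$ that is supported in $|\tau|<1$ and flat along $z=\pm1$. Moreover $R\Phi_0R=\Phi_0^{-1}$.
\end{lem}

\begin{proof}
The last identity holds for every $\zeta$. Consider the lifts to $\R\times[-1,1]$ that fix $\{z=-1\}$ pointwise. The lift of $\Phi$ translates $\{z=1\}$ by $2\pi m$ for some $m\in\Z$. We take $\zeta(1)=\pi m$, so that the lift of $\Phi_0$ fixes both boundary lines. The mean horizontal displacement is additive under composition, so we can choose $\int\zeta$ such that it vanishes for $\Phi_0$.

Near the boundary $\Phi_0$ is the time one map of a flat Hamiltonian. Cutting off this Hamiltonian, we write $\Phi_0$ as the product of a map of the required kind and a map with compact support in the interior. The latter has no Dehn twist and zero flux. It is therefore generated by a compactly supported Hamiltonian, by the theorems of Smale and Moser and the flux exact sequence \cite[Chapter 10]{McS}.
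\end{proof}

Let $\theta$ be an $M$-twist. The map $D_\zeta$ conjugates $\Phi_0D_\theta$ to $\Phi D_{\theta-2\zeta}$. The latter lifts to a map $F$ of the plane that equals $\Phi$ near $\overline U$ and is given outside $U$ by
$$F(x,y)=(p(x)-y,x).$$
Here $p-p_0$ is the odd $1$-periodic function defined by $(\theta-2\zeta)/\pi$, after adding an even integer on $z>z_*$ so that it vanishes for $|z|\ge1/4$. The poles of $p$ cut $\R$ into intervals $J$, each containing exactly one point of $\frac12\Z$. We fix $M$, depending only on $p_0$ and $\zeta$, so large that $|p'|\ge3$ everywhere. Then $p$ maps each $J$ onto $\R$, and $F$ maps $J\times\R$ homeomorphically onto $\R\times J$. We still have $\varsigma F\varsigma=F^{-1}$.

A \emph{rectangle} is a product $J\times J'$ of two such intervals. The \emph{itinerary} of a point $w$ is the sequence of rectangles $\RR_n\ni F^nw$. A time $n$ is \emph{good} if there is no cone point $o\in\RR_n$ with $Fo\in\RR_{n+1}$. Since the discs forming $U$ are small, $\RR_n\cap F^{-1}\RR_{n+1}$ is then disjoint from $\overline U$. We denote by $W^s(w)$ the set of points that have the same $\RR_n$ as $w$ for all $n\ge0$, and we define $W^u(w)$ in the same way with $n\le0$.

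\begin{prop}\label{prop_product}
For almost every $w\in J\times J'$ the following holds.
\begin{enumerate}
\item The good times have positive frequency in the future and in the past. If $Q(v)>0$, then $Q(DF^nv)$ grows at least exponentially.
\item $W^s(w)$ is the graph $x=x(y)$ of a $1$-Lipschitz function from $J'$ to a compact subset of $J$. The diameter of $F^nW^s(w)$ tends to $0$ along the $n$ such that $n-1$ is good.
\item The symmetric statement holds for $W^u(w)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w,w'$ lie in the same strip $J\times\R$. Set $v=w-w'$ and $v'=Fw-Fw'$. If each of the two points is outside $U$ or is a cone point, then $v'=(mv_1-v_2,v_1)$ with $|m|\ge3$. Hence
\begin{equation}\label{eq_cone}
Q(v')\ge Q(v)+\tfrac12|v|^2,\qquad\text{and}\quad|v_1'|\ge2|v_1|=2|v_2'|\ \text{ if }Q(v)\ge0 .
\end{equation}
For two distinct solutions $s,\tilde s$ of \eqref{eq_slow} we have
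$$\tfrac{d}{dt}Q(s-\tilde s)=2\big\langle s-\tilde s,\ \psi(|s|^2)s-\psi(|\tilde s|^2)\tilde s\big\rangle>0,$$
because $\psi(|s|^2)s$ is the gradient of a strictly convex function. So $Q(v')>Q(v)$ for all pairs of distinct nearby points.

Call \emph{$u$-arc} the graph $y=y(x)$ of a $1$-Lipschitz function on an interval, and set $\len\Gamma=\int\sqrt{Q(\dot\Gamma)}$ for such an arc $\Gamma$. By the above, the image of a $u$-arc $\Gamma\subset J\times\R$ is a $u$-arc, and $\len F\Gamma\ge\len\Gamma$. If $\Gamma$ is a graph over all of $J$, then $F\Gamma$ is a graph over $\R$. If $\Gamma$ avoids $U$, then \eqref{eq_cone} gives
\begin{equation}\label{eq_growth}
\len F\Gamma\ge\sqrt3\operatorname{width}\Gamma\ge\sqrt3\len\Gamma .
\end{equation}

Suppose that the full orbit of $w$ is defined and has no good time. A rectangle contains at most one cone point, so $w$ has the itinerary of a cone point $o$. The sequence $Q(F^nw-F^no)$ is bounded and non decreasing, and its increments are bounded below in terms of $|F^nw-F^no|$. Hence $F^nw-F^no\to0$ as $n\to\pm\infty$. The sequence is therefore zero, and $w=o$. So almost every orbit has a good time. Birkhoff's theorem on $\A$ now gives the positive frequency. The infinitesimal form of \eqref{eq_growth} completes the first assertion.

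Let $w$ have infinitely many good times in both directions. On a horizontal segment $J\times\{y\}$, the points that follow the itinerary of $w$ up to time $n$ form a non empty open interval. Each of these intervals is relatively compact in the preceding one. So the segment meets $W^s(w)$. If two points of $W^s(w)$ were joined by a segment with $Q>0$, the $n$-th image of this segment would be a $u$-arc in $\RR_n$ for all $n\ge0$. This contradicts \eqref{eq_growth}. Hence $W^s(w)$ is a $1$-Lipschitz graph, and it stays away from the poles since its image is bounded. By symmetry $W^u(w)$ is a $u$-arc. Applying \eqref{eq_growth} to the arcs $F^{-n}W^u(w)\subset W^u(F^{-n}w)$, we see that their width tends to $0$ along the good times $-n$. The statement on $F^nW^s(w)$ follows by symmetry again.
\end{proof}

\section{Bernoulli Reeb flows}\label{sec_reeb}
The map $n(x,v)=x\times v$ identifies the space of oriented great circles with $S^2$. It turns $\iota$ into $n\mapsto-n$, and $d\lambda_0$ into an invariant area form $\omega$ of total area $4\pi$. A function $E$ of $n$ defines a vector field $\xi_E$ on $P$ that preserves $\lambda_0$ and satisfies $\lambda_0(\xi_E)=E$. It commutes with $X$ and covers the Hamiltonian field of $E$. Let $r_\pm$ be the half-turn about $n_\pm=(1,\pm1,0)/\sqrt2$, and let $G\simeq(\Z/2\Z)^2$ be the group they generate.

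We first choose the drift. The $G$-invariant function $n_1n_2$ has saddles at the two poles, and a non degenerate extremum in each of the four quadrants bounded by its zero level. We label its level curves by $\alpha\in[-\pi/2,\pi/2]$, where $\alpha$ has the sign of $n_1n_2$ and $2|\alpha|$ is the area between the curve and the boundary of its quadrant. On each side of the level $0$, the half period at the level $E$ has the form $c_1(E)\log(1/|E|)+c_2(E)$, with $c_1,c_2$ smooth and $c_1>0$.

Choose a positive even function $\Theta(\alpha)$, smooth for $\alpha\neq0$, that equals this half period near $0$, satisfies $\alpha\Theta'(\alpha)<0$ for $0<|\alpha|<1/4$, and equals a constant $\Theta_*$ for $|\alpha|\ge1/4$. Then add to it $\kappa\chi(\alpha)$, where $\chi=0$ for $\alpha\le1/16$, $\chi=1$ for $\alpha\ge1/8$, and $\kappa$ is small. This does not affect the sign of $\Theta'$. The function $E=\int_0^\alpha d\alpha/\Theta$ is a smooth increasing function of $n_1n_2$, and its flow has half period $\Theta$. Let $[E_-,E_+]$ be its range. For $\kappa=0$, $E$ is odd in $\alpha$ and convex for $\alpha>0$, so
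\begin{equation}\label{eq_zone}
|E|<E_+/6\quad\text{for }|\alpha|\le1/4 .
\end{equation}

For large $T$ we set
$$a_0=-\log(1+E/T).$$
The Reeb field of $\lambda_{a_0}$ is $X+\xi_E/T$.

The unit vectors at $x=(0,0,1)$ form a Legendrian lift of the equator $\{n_3=0\}$. Let $\sigma(E)$, $E_-<E<E_+$, be its part above the quarter circle from $n_-$ to $n_+$. For a small fixed $\tau_0$, the points $\exp(\tau\xi_E+sX)\sigma(E)$ with $|\tau|<\tau_0$ and $s\in\R/2\pi\Z$ form a box $\B$, in which $\lambda_0=ds+E\,d\tau$. The four boxes $g\B$, $g\in G$, are disjoint, and we transport the coordinates to them by $G$. The map $\iota r_+r_-$ fixes $\sigma$ pointwise and reverses $X$ and $\xi_E$. So $\iota$ exchanges $g\B$ and $gr_+r_-\B$, and reads $(\tau,s,E)\mapsto(-\tau,-s,E)$. Near $n_\pm$, $(\tau,E)$ are angle and action coordinates up to constants. Hence the derivatives of order $j$ of the coordinates, and of the inverse chart, are $O(|E-E_\pm|^{-Cj})$.

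In each box we have
$$\lambda_{a_0}=\rho\,dt+T\,d\tau,\qquad\text{where }t=s-T\tau,\quad\rho=(1+E/T)^{-1}.$$
Define $z\in(-1,1)$ by $\rho=\rho_T-c_Tz/T$, where the constants are such that $z=\pm1$ for $E=E_\pm$. The constants $c_T$ are bounded and bounded away from $0$.

From $g\B$ the flow leads to $gr_\pm\B$, where $\pm$ is the sign of $E$. The points with $E=0$ converge instead to one of the two closed orbits above the saddles. Regard $\Theta$ as a function of $E$, and define $\beta(E)$ by $\exp(\Theta\xi_E)\sigma=\exp(\beta X)r_\pm\sigma$. Differentiating and applying $\lambda_0$ gives $\beta'=E\Theta'$. The passage to the next box is thus $D_\theta$, where
$$\theta=T\Theta+\beta,\qquad \frac{d\theta}{dE}=(T+E)\,\Theta'.$$
Above $n_\pm$ we have $\xi_E=E_\pm X$ and $r_\pm=\exp(\pi X)$. So, modulo $2\pi$,
$$\theta(E_-)=(T+E_-)\Theta_*+\pi,\qquad\theta(E_+)=(T+E_+)(\Theta_*+\kappa)+\pi .$$
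We restrict $T$ to the arithmetic progression on which the first number vanishes, and choose $\kappa=O(1/T)$ such that the second one vanishes too. Fix $\delta\in(0,1/8)$ such that $|z|\le\delta$ implies $|\alpha|\le1/16$ for all large $T$. Let $k_0$ and $M$ be given by section \ref{sec_model}. By \eqref{eq_zone}, $\theta$ is represented by an $M$-twist when $T$ is large.

We now insert $\Phi_0$. Let $\eta\ge T^{-1/3}$ be small and let $k=\eta^{-2}k_0(\eta^{-2}\tau,t,z)$. On $\B$ consider the form
$$\lambda'=\rho\,dt+(T+c_Tk/T)\,d\tau=(1+c_Tk/T^2)(\rho'\,dt+T\,d\tau),\qquad\rho'=\frac{\rho}{1+c_Tk/T^2}.$$
The kernel of $d\lambda'$ is spanned by $\partial_\tau+k_z\partial_t-k_t\partial_z$, so the passage through $\B$ is $\Phi_0$. For large $T$ the substitution $\rho\mapsto\rho'$ is a diffeomorphism of $\B$, equal to the identity for $|\tau|\ge\eta^2$. It carries $\lambda'$ to $\lambda_{a_0+a_1}$, where
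\begin{equation}\label{eq_plug}
a_1=T^{-2}\eta^{-2}\,k_1(\eta^{-2}\tau,\ s-T\tau,\ z).
\end{equation}
The function $k_1$ stays in a $C^\infty$-bounded set. It is flat along $z=\pm1$, and it vanishes when its first argument is outside $(-1,1)$. We use the same formula on $r_+\B$, extend $a_1$ to the two other boxes as an even function, and set $a_1=0$ elsewhere. By flatness $a_1$ is smooth on $P$.

\begin{prop}\label{prop_bernoulli}
For large $T$ as above, the Reeb flow of $\lambda_{a_0+a_1}$ is Bernoulli for the contact volume and has a positive Lyapunov exponent.
\end{prop}

\begin{proof}
The passage through the last two boxes is $R\Phi_0^{-1}R=\Phi_0$. Let $\mathcal S\simeq\operatorname{int}\A\times G$ be the union of the four annuli $\{\tau=\tau_0/2\}$. It meets almost every orbit, and the return time is integrable. The return map is
$$(w,g)\mapsto(\Phi_0D_\theta w,\ gr_\pm),\qquad\pm=\operatorname{sign}(z-z_*).$$
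We lift it to $(w,g)\mapsto(Fw,gr_J)$ for $w\in J\times\R$, where $r_J=r_-$ if $J$ contains an integer and $r_J=r_+$ otherwise. By Proposition \ref{prop_product} and recurrence to compact sets without cone points, the flow has a positive exponent almost everywhere. As it preserves a volume, it also has a negative one.

We can thus apply Pesin's theory \cite{BP} to this smooth flow on a closed manifold. Up to a null set, $\mathcal S$ is a countable union of compact sets, the Pesin sets. On each of them the local weak stable manifolds cut $\mathcal S$ along $C^1$ curves $V^s(w)$ of uniform size, and the holonomy along these curves between two transversals is absolutely continuous. A null set meets the stable curve of almost every point in a set of length zero. The same holds for unstable curves. We may assume that each Pesin set lies in one rectangle and contains no cone point.

The points where $F$ is undefined converge to the closed orbits above the saddles. So all iterates of $F$ are defined on $V^s(w)$, and by connectedness $V^s(w)\subset W^s(w)$, provided the size is small enough. Almost every orbit visits some Pesin set at infinitely many times $n$ such that $n-1$ is good. By Proposition \ref{prop_product}, for one of these times we have
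\begin{equation}\label{eq_pesin}
F^nW^s(w)\subset V^s(F^nw).
\end{equation}
So the whole curve $W^s(w)$ is $C^1$ and lies in the weak stable manifold of $w$. The symmetric statement holds for $W^u(w)$.

Let $q$ be a continuous function on $P$, and let $q^\pm$ be its forward and backward time averages. Call a point typical if it has all the above properties and $q^+=q^-$ there. Fix $g\in G$ and a rectangle $J\times J'$. Take typical points $w,w'$ in it such that almost all points of $W^u(w)$ and $W^u(w')$ are typical. For each typical $w_1\in W^u(w)$, the curve $W^s(w_1)$ meets $W^u(w')$ at a point $w_2$, since the two curves cross the rectangle. For a set of $w_1$ of positive length, \eqref{eq_pesin} holds with the same $n$, the same itinerary up to time $n$ and the same Pesin set. At time $n$ the relevant pieces of the two unstable curves have slope at most $1/2$ by \eqref{eq_cone}, so they are transverse to the curves $V^s$. By absolute continuity the points $w_2$ fill a set of positive length, and one of them is typical. Therefore
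$$q^-(w)=q^-(w_1)=q^+(w_1)=q^+(w_2)=q^-(w_2)=q^-(w').$$

So $q^+$ is almost everywhere equal to a constant $c(J,J',g)$ on $J\times J'\times\{g\}$. For every $J''$, the set $F(J\times J')$ meets $J''\times J$ in a non empty open set. Hence $c(J,J',g)=c(J'',J,gr_J)$ for all $J,J',J''$. It follows that $c$ depends only on $g$, and then that it is constant, since $r_+$ and $r_-$ generate $G$. The flow is ergodic. Finally, an ergodic contact flow whose Lyapunov exponents transverse to the flow are non zero is Bernoulli \cite[Theorem 3.6]{Katok94}.
\end{proof}

\section{Ergodic spheres}\label{sec_spheres}

\begin{thm}\label{theo_main}
For every $\e>0$ there is a function $f\in C^\infty(S^2)$ with $\|f\|_{2+1/100}<\e$ such that the geodesic flow of $e^{2f}g_0$ is Bernoulli for the Liouville measure and has a positive Lyapunov exponent. In particular this flow is ergodic and mixing.
\end{thm}

By the solution of Weyl's problem \cite{Nirenberg}, a smooth metric of positive curvature on $S^2$ is induced by a smooth embedding into $\R^3$. Hence:

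\begin{cor}\label{coro_convex}
There exist smooth closed convex surfaces in $\R^3$, with Gauss curvature uniformly as close to $1$ as desired, whose geodesic flow is ergodic. Almost all their geodesics are equidistributed, and so dense, in the unit tangent bundle.
\end{cor}

The rest of the section proves the theorem. The function $a_1$ has size about $T^{-2}$ and frequency about $T$, which is far from the hypothesis of Theorem \ref{theo_osc}. We will lower this frequency by stretching the boxes in the direction of $\tau$ by a factor $N$.

We take $T=N^{2.9}+O(1)$ in the progression of section \ref{sec_reeb}, and $\eta=N^{-\e_1}$, where $\e_1>0$ will be fixed below. A family is called \emph{moderate} if its $C^j$ norm is $O(\eta^{-C(j+1)})$ for all $j$, with $C$ independent of $j$ and $\e_1$. Compositions of moderate families are moderate. Let $O_1=n(\B)$ and $O_2=n(r_+\B)$. They carry the Darboux coordinates $(\tau,E)$, and we set
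$$O_i^\eta=\{|\tau|\le\eta^2,\ (1-\eta)E_-\le E\le(1-\eta)E_+\}\subset O_i .$$
Let $(\vartheta,c)$ be the longitude and the height $n_3$ on $S^2$, and let $c_i=i/3$. The flow of an odd Hamiltonian on $S^2$ lifts to a flow on $P$ that preserves $\lambda_0$ and commutes with $\iota$. We denote a map and its lift by the same letter.

\begin{lem}\label{lem_position}
There are a constant $l$ and diffeomorphisms $\Gamma$, generated by odd Hamiltonians and with moderate lifts, such that for $i=1,2$ the set $\Gamma^{-1}(O_i^\eta)$ lies in a small neighborhood of $(\vartheta,c)=(0,c_i)$, and on this set
$$\tau\circ\Gamma=\big(c^2-c_i^2-\vartheta/N\big)/l .$$
\end{lem}

\begin{proof}
Complete $c^2-c_i^2-\vartheta/N$ to a Darboux chart centred at $(0,c_i)$ that depends smoothly on $1/N$. Join these two germs of charts to the germs of $(\tau,E)$ at the origins of $O_1$ and $O_2$ by paths of germs of Darboux charts. We do it in such a way that the two base points and their antipodes stay distinct. Cutting off the generating Hamiltonians and extending them as odd functions, we get a $C^\infty$-bounded family $\Gamma_2$ that matches the charts on a fixed small square.

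It remains to find a moderate $\Gamma_1$ that reads $(\tau,E)\mapsto(l\tau,E/l)$ on each $O^\eta_i$, for a large constant $l$. Then $\Gamma=\Gamma_1^{-1}\Gamma_2$ will do. For small $d>0$ consider on $O_i$ the Hamiltonian
$$d\cdot\tau E\,\chi(\tau/d)\,\chi_d(E),$$
extended as an odd function. Here $\chi$ has compact support and equals $1$ on $[-1,1]$. The function $\chi_d$ equals $1$ on $(1-d/2)[E_-,E_+]$, is supported in $(1-d/4)[E_-,E_+]$, and satisfies $\chi_d^{(j)}=O(d^{-j})$. We let $d$ increase from $\eta$ to a small constant $d_0$, with $\log d$ as time. Since $(1-\eta)e^{\eta-d}\le1-d/2$, the image of $O_i^\eta$ stays in the region where the cutoffs equal $1$, and the flow reads $(e^{d-\eta}\tau,e^{\eta-d}E)$ on $O_i^\eta$. We then keep $d=d_0$ for a bounded time, until the factor $l$ is reached.

In the coordinates $(\tau,E)$ the derivatives of order $j\ge1$ of the vector field are $O(\eta^{1-j})$, and the total time is $\log(1/\eta)+O(1)$. By Gronwall's lemma the flow is moderate. So is its lift, since $s$ is obtained by a quadrature. The charts are moderate on the support.
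\end{proof}

Let $\Sigma(\vartheta,c)=(\vartheta+Nc^2,c)$, the time $N$ map of the odd Hamiltonian $c^3/3$. Its lift is the rotation of angle $Nc^2$ about the third axis composed with $\varphi_{-2Nc^3/3}$, so $\|\Sigma\|_j=O(N^j)$. We denote by $\mathcal Fw(n)$ the mean of a function $w$ on the great circle with pole $n$. This is the Funk transform.

\begin{lem}\label{lem_funk}
For every function $w$ on $S^2$ we have $\|\mathcal F(w\circ\Sigma)\|_1\le CN^{1/2}\|w\|_1$.
\end{lem}

\begin{proof}
The transform $\mathcal F$ commutes with every Killing field $W$, and
$$W(w\circ\Sigma)=(Wc)\,q+O(\|w\|_1),\qquad q=2Nc\,(\partial_\vartheta w)\circ\Sigma .$$
We must bound the integral of $(Wc)q$ along a great circle, on which $\ddot c=-c$. The set $\{|\dot c|\le N^{-1/2}\}$ contributes at most $CN\|w\|_1\int|\ddot c|\le CN^{1/2}\|w\|_1$. Its complement consists of at most two arcs, on which
$$q=\dot c^{-1}\Big(\tfrac{d}{dt}(w\circ\Sigma)+O(\|w\|_1)\Big).$$
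On these arcs the supremum and the total variation of $Wc/\dot c$ are $O(N^{1/2})$. An integration by parts concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main}]
Let $\Xi=\Gamma\circ\Sigma$ and $h_i=a_i\circ\Xi$. Then $a_0+a_1\sim h_0+h_1$. By Proposition \ref{prop_bernoulli} it suffices to show that $h_0+h_1\sim f$, with $f$ basic and $\|f\|_{2+1/100}\to0$.

Set $\mu_0=N^{1.01}$ and $\mu_1=N^{1.91}$. We fix $\e_1$ so small that the finitely many powers $\eta^{-C}$ occurring below are at most $N^{0.01}$. We have $h_0=T^{-1}w\circ\Sigma\circ n$ with $w$ bounded and moderate. So
$$h_0\text{ has frequency at most }\mu_0,\qquad\|h_0\|_0\lesssim N^{-2.9}.$$
At the points that $\Xi$ sends above $O_i^\eta$, Lemma \ref{lem_position} gives
$$\tau\circ\Xi=-\frac{\vartheta}{lN}+\text{a locally constant function}.$$
Hence all derivatives of $T\tau\circ\Xi$ are $O(N^{1.9})$ there. So the derivatives of order $j\ge1$ of the three arguments of $k_1$ in \eqref{eq_plug}, composed with $\Xi$, are $O(\mu_1^j)$. The same holds above $-O_i^\eta$ by symmetry. At all other points, every derivative of $h_1$ is smaller than any power of $N$, because $k_1$ is flat along $z=\pm1$. Thus
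$$h_1\text{ has frequency at most }\mu_1,\qquad\|h_1\|_0\lesssim N^{-5.79}\le\mu_1^{-3.03}.$$

The function $h_0$ is slightly too large for Theorem \ref{theo_osc}, so we do the first step separately. By Lemma \ref{lem_sharp} we have $h_0=Xu+\phi$, where $u$ and $\phi$ have frequency at most $\mu_0$ and $\|u\|_0\lesssim N^{-2.9}$. The map $\varphi_\pi(x,v)=(-x,-v)$ preserves $h_0$ and $X$, commutes with $\iota$, and preserves the space of basic functions. Averaging, we may therefore assume that $\phi(-x)=\phi(x)$. Integration along great circles gives $\mathcal F\phi=T^{-1}w\circ\Sigma$. On the projective plane $\mathcal F^2$ is an invertible elliptic pseudodifferential operator of order $-1$ \cite{Guillemin}, so $\|\phi\|_0\le C_r\|\mathcal F^2\phi\|_r$ for every $r>1$. Lemma \ref{lem_funk} and interpolation give
$$\|\phi\|_0\lesssim T^{-1}N^{0.51}\lesssim N^{-2.39}\le\mu_0^{-2.2}.$$
Apply Lemma \ref{lem_step} with $f=0$. We get $h_0\sim\phi+h'$, and since $Xu=h_0-\phi$, formula \eqref{eq_step} gives
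$$\|h'\|_0\le C\|u\|_1\big(\|h_0\|_1+\|\phi\|_1\big)\lesssim\mu_0^2N^{-2.9}N^{-2.39}=N^{-3.27}\le\mu_0^{-3.2}.$$

Now the first part of Theorem \ref{theo_osc} applies to $(\phi,h')$, with $\mu=\mu_0$ and $\gamma=0.2$. Composing the two diffeomorphisms, we obtain a $C^1$-bounded family $\Psi$ such that $\Psi^*\lambda_{h_0}=\lambda_{f'+h''}$. Here $f'$ is basic, $\|f'\|_0\lesssim\mu_0^{-2.2}$ and $\|h''\|_0\lesssim N^{-6}$, and $\Psi$, $f'$, $h''$ have frequency at most $\mu_0$. Hence
$$h_0+h_1\sim f'+(h''+h_1\circ\Psi).$$
Both terms have frequency at most $\mu_1$. We have $\|f'\|_2\lesssim\mu_0^{-0.2}\le\mu_1^{-0.03}$ and $\|h''+h_1\circ\Psi\|_0\lesssim\mu_1^{-3.03}$. The second part of Theorem \ref{theo_osc}, with $\mu=\mu_1$ and $\gamma=0.03$, gives a smooth basic function $f\sim h_0+h_1$ with $\|f-f'\|_{2.015}\to0$. Since $\|f'\|_{2.015}\to0$, the theorem follows.
\end{proof}

\section{Lorentzian Liouville examples}\label{sec_liouville}
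The Abel equation used in \cite{MS} does not require a Killing field. A quadratic first integral is enough, as for the Riemannian Liouville surfaces studied by Kiyohara \cite{Kiyohara}. In Lorentzian signature the timelike geodesics impose no condition, and this leaves one function free even on the M\"obius strip.

\begin{thm}\label{theo_mobius}
Let $a$ be a positive $\pi$-periodic analytic function. On $\R/2\pi\Z\times\R$ set
$$g=\big(a(u)^2+r^2\big)\big(du^2-m(r)^2dr^2\big),\qquad m(r)=\frac1\pi\int_0^\pi\frac{a(u)\,du}{a(u)^2+r^2}.$$
Then $g$ is analytically conformal to de Sitter space, and its quotient by $(u,r)\mapsto(u+\pi,-r)$ is a spacelike Zoll M\"obius strip. For $a=1+\e\cos2ju$, with $j\ge2$ and $\e\neq0$ small, the curvature is not constant.
\end{thm}

\begin{proof}
The function $v=\int_0^rm$ ranges over $(-\pi/2,\pi/2)$. So $g$ is conformal to the flat cylinder of circumference $2\pi$ and height $\pi$, as is de Sitter space, which is the case $a=1$.

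Parametrize a spacelike geodesic by $ds/(a^2+r^2)$, where $s$ is the arc length. The variables separate: there is a constant $c\ge0$ such that
$$\dot u^2=a(u)^2+c^2,\qquad m(r)^2\dot r^2=c^2-r^2 .$$
For $c=0$ the geodesic is the circle $r=0$. For $c>0$, $r$ oscillates symmetrically between $-c$ and $c$, with half period
$$\int_{-c}^c\frac{m(r)\,dr}{\sqrt{c^2-r^2}}=\frac1\pi\int_0^\pi\!\!\int_{-c}^c\frac{a(u)\,dr\,du}{(a(u)^2+r^2)\sqrt{c^2-r^2}}=\int_0^\pi\frac{du}{\sqrt{a(u)^2+c^2}} .$$
This is the time $u$ needs to advance by $\pi$. So every spacelike geodesic is a graph with $r(u+\pi)=-r(u)$, and it projects to a simple closed curve of the M\"obius strip. These curves form a connected smooth family, so they have the same length by the first variation formula.

Along $r=0$ the curvature equals $m(0)^{-2}a^{-4}-a^{-2}(\log a)''$. For $a=1+\e\cos2ju$ this is $1+4(j^2-1)\e\cos2ju+O(\e^2)$.
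\end{proof}

\end{document}
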